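\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,enumerate,hyperref}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\veps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Continuity and shocks for the nonlocal pressure equation]{Continuity and shocks for the porous medium equation with nonlocal pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
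We settle the continuity problem for
\[
\partial_t u=\nabla\cdot\big(u^{m-1}\nabla(-\Delta)^{-\sigma}u\big),\qquad m>1,\quad \sigma\in(0,1),
\]
in every dimension. For $m=2$, solutions are known to be H\"older continuous for all $\sigma$. We show that for every other $m$ there is a sharp threshold at $\sigma=\frac12$. Bounded nonnegative weak solutions of finite energy are H\"older continuous when $\sigma<\frac12$. They have a logarithmic modulus of continuity when $\sigma=\frac12$, and for $m>2$ no H\"older estimate holds there. When $\sigma>\frac12$ and $m\neq2$, smooth data can produce discontinuous solutions. In this range every nonzero bounded integrable datum on the line has uncountably many weak solutions, which contradicts a uniqueness statement in the literature. We also prove infinite speed of propagation for $1<m<2$ in all dimensions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
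\tableofcontents

\section{Introduction}

This paper is about the regularity of nonnegative solutions of the fractional pressure equation
\begin{align}
\partial_t u-\nabla\cdot\big(u^{m-1}\nabla(-\Delta)^{-\sigma}u\big)&=0 &&\text{in }\ \R^d\times(0,\infty),\label{FPE}\tag{FPE}\\
u(\cdot,0)&=u_0 &&\text{in }\ \R^d,\label{IC}\tag{IC}
\end{align}
where $d\ge1$, $m>1$, and $\sigma\in(0,1)$. For $m=2$ this is the model of Caffarelli and V\'azquez \cite{CV11}, and its solutions are H\"older continuous for every $\sigma$ \cite{CSV,CV15}. For $m\ne2$, weak solutions were constructed by Stan, del Teso, and V\'azquez \cite{STV16,STV19}, and they can be approximated numerically \cite{dTJ,dTGJ}. Whether they are continuous has remained open, even for $d=1$.

The answer is different from the one for $m=2$. With $s=1-\sigma$ and $p=(-\Delta)^{-\sigma}u$, the equation reads
\[
\partial_t u-(m-1)u^{m-2}\,\nabla p\cdot\nabla u+u^{m-1}(-\Delta)^s u=0 .
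\]
If $m=2$, all level sets of $u$ are transported by the same velocity field. If $m\neq2$, the velocity depends on the level, as in the Burgers equation, and this effect competes with a degenerate diffusion of order $2s$. We prove that the outcome is as follows.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c}
 & $1<m<2$ & $m>2$\\ \hline
$\sigma<\frac12$ & H\"older continuous & H\"older continuous, exponent at most $\frac{1-2\sigma}{m-1}$ in general\\
$\sigma=\frac12$ & continuous & continuous, not H\"older in general\\
$\sigma>\frac12$ & shocks for some smooth data & shocks for all nonzero data of compact support
\end{tabular}
\end{center}
By a shock we simply mean a discontinuity at a positive time. The continuity results hold for all bounded weak solutions of finite energy, however they are constructed.

We obtain two more results. First, for $\sigma>\frac12$ and $m\ne2$, weak solutions are not unique in dimension one. This contradicts \cite[Theorem 5.2]{STV18}, which is quoted in \cite[Theorem 2.1(d)]{dTJ}; see Remark \ref{rem:uniq}. Second, for $1<m<2$ the speed of propagation is infinite in every dimension.

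The main difficulty is the critical case $\sigma=\frac12$. There $\nabla p$ is a Riesz transform of $u$, and the drift felt at scale $r$ can be as large as $|\log r|$. For $m=2$ this drift is removed by a moving frame \cite{CV15}, but for $m\neq2$ no frame works for all levels at once. Instead we prove a Harnack inequality for $\sup u-u$ that is \emph{linear} in the size $A$ of the drift: if $u$ lies on average a fraction $Y$ below its supremum, then the supremum drops by a fraction of order $Y/A$ at the next scale. At the same time the drift grows by at most a multiple of $Y$. Hence $\log A$ can only grow as fast as $\log\sup u$ decays, and continuity follows.

\smallskip
\emph{Discussion of literature:} The case $m=2$, $d=1$ goes back to the dislocation model of \cite{BKM}. The H\"older theory of \cite{CSV} was extended in \cite{ITV} to the model of \cite{BIK}, where the pressure law is nonlinear but the mobility is still linear. For \eqref{FPE}, finite speed of propagation for $m\geq2$ and infinite speed for $m<2$, $d=1$ are proved in \cite{STV16,STV19}; see \cite{dTGJ} for a recent account. Chodron de Courcel \cite{CdC} obtains lower bounds for sublinear mobilities in the periodic setting. He records the regularity question as open and suggests that De Giorgi's method might apply. At the Newtonian endpoint $\sigma=1$, where there is no diffusion, discontinuous solutions are known \cite{CGV1,CGV2}. For the fractal Burgers equation, which has a comparison principle, a nondegenerate diffusion, and a local drift, the analogous threshold is established in \cite{ADV,KNS} and non-uniqueness in \cite{AA}.

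We borrow several tools. Entropy inequalities for nonlocal equations appear in \cite{Al,CJ}, and our commutator argument is modelled on \cite{CET}. The moving frame and the use of the nonlocal cross term in De Giorgi's method come from \cite{CVa,CCV}. Weighted $L^1$ estimates for fractional diffusion are used in \cite{BV}, and Harnack inequalities without waiting time for linear nonlocal equations are proved in \cite{LW}. In Section \ref{sec:shocks} we use the classical proof of semiconcavity by variation of characteristics \cite{CS}, and the idea of producing non-entropic shocks by a flux constraint \cite{CG}.

Section \ref{sec:prelim} fixes notation and recalls the existence theory, and Section \ref{sec:main} introduces entropy solutions and states the main results. In Section \ref{sec:entropy} we derive the entropy inequalities and prove infinite speed of propagation. Continuity is proved in Section \ref{sec:cont}, and the negative results in Section \ref{sec:shocks}. The appendix contains a vanishing viscosity construction.

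\section{Preliminaries}\label{sec:prelim}

Throughout the paper,
\[
s=1-\sigma,\qquad f(\xi)=\xi^{m-1},\qquad g(\xi)=\xi^{\frac{m+1}2},\qquad \jb x=(1+|x|^2)^{\frac12},\qquad \psi(x)=\jb x^{-d-2s},
\]
and $a_\pm=\max\{\pm a,0\}$. Suprema and infima are essential ones, and $\iint$ denotes integration in $(x,t)$.

Let $\LL=-(-\Delta)^s$ and $\D=\nabla(-\Delta)^{-\sigma}$, so that $\nabla\cdot\D=\LL$. There is $c_0=c_0(d,s)>0$ such that, with $\dd\nu=c_0|z|^{-d-2s}\dd z$ and for any $\rho>0$, we have $\LL=\LL_\rho+\LL^\rho$ and $\D=\D_\rho+\D^\rho$, where (see \cite{BIK})
\begin{align*}
\LL_\rho w(x)&=2s\,\mathrm{P.V.}\!\int_{|z|<\rho}(w(x+z)-w(x))\dd\nu, & \LL^\rho w(x)&=2s\int_{|z|>\rho}(w(x+z)-w(x))\dd\nu,\\
\D_\rho w(x)&=\int_{|z|<\rho}(w(x+z)-w(x))\,z\dd\nu, & \D^\rho w(x)&=\int_{|z|>\rho}w(x+z)\,z\dd\nu .
\end{align*}
By Taylor's formula and the inequality $\psi*\psi\le C\psi$,
\begin{equation}\label{eq:taylor}
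|\LL_\rho\zeta(x)|+|\nabla\cdot\D_\rho\zeta(x)|\le C\rho^{2-2s}\sup_{B_\rho(x)}|D^2\zeta|\qquad\text{and}\qquad|\LL^1\psi|\le C\psi .
\end{equation}
We also need a regularized nonlocal gradient,
\[
P_\delta w(x)=\int w(x+z)G_\delta(z)\dd z,\qquad G_\delta(z)=c_0\,z\,(|z|\vee\delta)^{-d-2s}.
\]
Here $|\nabla G_\delta|\le C(\delta+|z|)^{-d-2s}$. Computing $\nabla\cdot G_\delta$ inside and outside $B_\delta$ gives
\begin{equation}\label{eq:divP}
\nabla\cdot P_\delta w(x)=2s\int_{|z|>\delta}\big(w(x+z)-w_\delta(x)\big)\dd\nu,\qquad\text{where}\quad w_\delta(x)=\fint_{B_\delta(x)}w .
\end{equation}

For $a,b\geq0$ we have the elementary inequality
\begin{equation}\label{eq:g}
(a\vee b)^{\frac{m-1}2}|a-b|\le|g(a)-g(b)| .
\end{equation}
Let $0\le u\in L^1\cap L^\infty$ with $g(u)\in H^s$. By \eqref{eq:g} and the Cauchy--Schwarz inequality, the integral $\D_1u$ converges absolutely a.e.\ in $\{u>0\}$, and $u^{(m-1)/2}\D_1u\in L^2$. Products $q(u)\D u$ with $q(0)=0$ are taken to be zero on $\{u=0\}$. Thus the flux $f(u)\D u$ is a well defined element of $L^2+L^\infty$. If the distribution $\D u$ is locally integrable, mollification shows that this is the usual product.

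\begin{definition}
An \emph{energy solution} of \eqref{FPE} on an open interval $I$ is a function $0\le u\in L^\infty(I;L^1\cap L^\infty(\R^d))$ such that $g(u)\in L^2_{\rm loc}(I;H^s(\R^d))$ and $\partial_tu=\nabla\cdot(f(u)\D u)$ in the sense of distributions.
\end{definition}

We always use the representative that is weakly-$*$ continuous in time, and \eqref{IC} is understood in this sense. Energy solutions are preserved by translations and by the scaling
\begin{equation}\label{eq:scaling}
\tilde u(x,t)=\mu^{-1}u(rx,r^{2s}\mu^{1-m}t),\qquad\text{for which}\qquad \D^1\tilde u=\mu^{-1}r^{2s-1}\D^ru
\end{equation}
at corresponding points. The following result is contained in \cite[Section 2]{STV19}.

\begin{theorem}\label{thm:STV}
Assume $d\geq1$, $m>1$, $\sigma\in(0,1)$, and $0\le u_0\in L^1\cap L^\infty(\R^d)$. Then \eqref{FPE}--\eqref{IC} has an energy solution $u$ which conserves mass and satisfies $\|u(\cdot,t)\|_{L^\infty}\to0$ as $t\to\infty$. If $m\ge2$ and $u_0$ has compact support, then so has $u(\cdot,t)$ for every $t>0$.
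\end{theorem}

\section{Entropy solutions and main results}\label{sec:main}

\subsubsection*{Entropy solutions}
An \emph{entropy triple} consists of a convex $\eta\in W^{2,\infty}_{\rm loc}([0,\infty))$ and functions $\Gamma,\Phi\in C^1([0,\infty))$ with
\[
\Gamma''=f\eta''\qquad\text{and}\qquad\Gamma'+\Phi'=f\eta',\qquad\text{so that}\qquad\Phi''=f'\eta' .
\]
Smooth positive solutions satisfy $\partial_t\eta(u)=\nabla\cdot(\Phi'(u)\D u)+\Gamma'(u)\LL u$. For $F\in\{\Gamma,\Phi\}$ let
\[
R_F(a,b)=F(b)-F(a)-F'(a)(b-a)=\int_{a\wedge b}^{a\vee b}|b-\xi|\,F''(\xi)\dd\xi .
\]
Inside integrals, $R_F$ stands for $R_F(u(x,t),u(x+z,t))$. By \eqref{eq:g}, for $a,b$ in a bounded set,
\begin{equation}\label{eq:Rbounds}
0\le R_\Gamma(a,b)\le C|g(a)-g(b)|^2\qquad\text{and}\qquad|R_\Phi(a,b)|\le C|g(a)-g(b)| .
\end{equation}
Hence all integrals in the next definition converge absolutely.

\begin{definition}
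An energy solution is an \emph{entropy solution} if, for all entropy triples, all $\rho>0$, and all $0\le\zeta\in C_c^\infty(\R^d\times I)$,
\begin{equation}\label{E}\tag{E}
\begin{split}
&-\iint\eta(u)\zeta_t+\iint\int_{|z|<\rho}\big(2s\,\zeta R_\Gamma-(z\cdot\nabla\zeta)R_\Phi\big)\dd\nu\\
&\qquad\le\iint\Big(\Gamma(u)\LL_\rho\zeta+\Phi(u)\nabla\cdot\D_\rho\zeta+\zeta\,\Gamma'(u)\LL^\rho u-\Phi'(u)\nabla\zeta\cdot\D^\rho u\Big).
\end{split}
\end{equation}
\end{definition}

For $\sigma\le\frac12$ every energy solution is an entropy solution (Proposition \ref{prop:chain}). For $\sigma>\frac12$, entropy solutions exist for all data in $L^1\cap L^\infty$ (Lemma \ref{lem:visc}).

\subsubsection*{Main results}

\begin{theorem}[Continuity]\label{thm:cont}
Assume $d\ge1$, $m>1$, $\sigma\in(0,\frac12]$, and $u$ is an energy solution on $(0,T)$ with $\|u(\cdot,t)\|_{L^1}+\|u(\cdot,t)\|_{L^\infty}\le M$. Then $u$ is continuous in $\R^d\times(0,T)$. If $0<\tau\le t,t'<T$ and $r=|x-x'|+|t-t'|\le\frac12$, then
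\[
|u(x,t)-u(x',t')|\le\begin{cases}C\,r^\alpha&\text{if }\sigma<\frac12,\\ C\,|\log r|^{-\alpha}&\text{if }\sigma=\frac12,\end{cases}
\]
where $\alpha=\alpha(d,m,\sigma)>0$ and $C=C(d,m,\sigma,M,\tau)$.
\end{theorem}

The solutions with measure data constructed in \cite{STV19} are energy solutions on $(\tau,\infty)$ for every $\tau>0$, so they are covered too. The next result shows that the range of $\sigma$ is optimal for every $m\neq2$.

\begin{theorem}[Loss of regularity]\label{thm:shock}
Assume $d\geq1$.
\begin{enumerate}[\rm(a)]
\item Let $m>2$, let $0\le u_0\in L^\infty$ be nonzero with compact support, and let $u$ be given by Theorem \ref{thm:STV}. Then for every $t_1>0$ there is $t_2>t_1$ such that, in $\R^d\times[t_1,t_2]$:
\begin{enumerate}[\rm(i)]
\item if $\sigma>\frac12$, $u$ is not continuous;
\item if $\sigma=\frac12$, $u$ has no spatial modulus of continuity $C|\log r|^{-\gamma}$ with $\gamma>\frac1{m-1}$;
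\item if $\sigma<\frac12$, $u$ has no spatial modulus of continuity $Cr^\gamma$ with $\gamma>\frac{1-2\sigma}{m-1}$.
\end{enumerate}
\item Let $1<m<2$ and $\sigma>\frac12$. Then there are $0\le u_0\in C_c^\infty(\R^d)$ and an entropy solution of \eqref{FPE}--\eqref{IC} which is not continuous in $\R^d\times(0,\infty)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Non-uniqueness]\label{thm:nonuniq}
Assume $d=1$, $1<m\neq2$, $\sigma>\frac12$, and $0\le u_0\in L^1\cap L^\infty(\R)$ is nonzero. Then \eqref{FPE}--\eqref{IC} has uncountably many energy solutions that conserve mass and are bounded by $2\|u_0\|_{L^\infty}$.
\end{theorem}

\begin{remark}\label{rem:uniq}
These solutions are weak solutions in the sense of \cite{STV18,dTJ}. The uniqueness proof in \cite{STV18} rests on the claim that the primitive of a weak solution is a viscosity solution of the integrated equation. The argument given there shows this for limits of vanishing viscosity. In the convergence results of \cite{dTJ}, ``the weak solution'' should therefore be read as the derivative of the viscosity solution. We do not study uniqueness for $\sigma\le\frac12$ or for $d\ge2$.
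\end{remark}

\begin{theorem}[Infinite speed of propagation]\label{thm:pos}
Assume $d\ge1$, $1<m<2$, $\sigma\in(0,1)$, and $u$ is an entropy solution. Then for a.e.\ $t$, either $u(\cdot,t)\equiv0$ or $u(\cdot,t)>0$ a.e.\ in $\R^d$.
\end{theorem}

By conservation of mass, the first alternative does not occur when $u_0\not\equiv0$ and $u$ is given by Theorem \ref{thm:STV} (for $\sigma\le\frac12$) or by Lemma \ref{lem:visc} (for $\sigma>\frac12$).

\section{Entropy inequalities and infinite speed of propagation}\label{sec:entropy}

We first simplify \eqref{E}. It does not change if we add constants to $\Gamma$ and $\Phi$. Since $\nabla\cdot\D=\LL$, it also does not change if we add a linear function to $\Gamma$ and subtract it from $\Phi$. So we may normalize $\Gamma(0)=\Gamma'(0)=\Phi(0)=0$, and then $|\Phi'|\le Cf$ on bounded sets. We have
\[
\Phi'(u)\D_\rho u=\D_\rho\Phi(u)-\int_{|z|<\rho}R_\Phi\,z\dd\nu,\qquad 2s\int_{|z|>\rho}R_\Gamma\dd\nu=\LL^\rho\Gamma(u)-\Gamma'(u)\LL^\rho u .
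\]
Since $\D_\rho$ is antisymmetric and $\LL^\rho$ is symmetric, \eqref{E} is for each $\rho$ equivalent to
\begin{equation}\label{E'}\tag{E$'$}
-\iint\eta(u)\zeta_t+\iint\Phi'(u)\D u\cdot\nabla\zeta+2s\iint\int\zeta R_\Gamma\dd\nu\le\iint\Gamma(u)\LL\zeta .
\end{equation}
It is enough to check \eqref{E'} for smooth $\eta$ with $\eta''=0$ near $0$. Indeed, a general $\eta''$ is a bounded a.e.\ limit of such functions, and we can pass to the limit by dominated convergence and Fatou's lemma.

\begin{proposition}\label{prop:chain}
Assume $m>1$ and $\sigma\le\frac12$. Then every energy solution is an entropy solution.
\end{proposition}

\begin{proof}
Let $\eta$ be smooth with $\eta''=0$ on $[0,k]$, $k>0$. We work on a compact time interval containing the support of $\zeta$, and constants may depend on $u,\eta,\zeta$. Let $J=f(u)\D u$ and $\delta<\frac12$. As in \eqref{eq:divP}, a subscript $\delta$ on a function denotes its average over balls of radius $\delta$. Put
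\[
\Omega_\delta=\{u_\delta\ge k\},\qquad\varpi(r)^2=\iint\min\{1,r^2|\xi|^2\}\,|\widehat{g(u)}(\xi,t)|^2\dd\xi\dd t .
\]
Then $\|g(u)(\cdot+z)-g(u)\|_{L^2}\le C\varpi(|z|)\le C|z|^s$ and $\int_0^1\varpi(r)^2r^{-1-2s}\dd r<\infty$. As $1/(r|\log r|)$ is not integrable at $0$, there is a sequence $\delta\to0$ along which
\begin{equation}\label{eq:seq}
\delta^{-2s}\varpi(\delta)^2|\log\delta|\to0 .
\end{equation}

\noindent\emph{Step 1: A commutator estimate.} Let $\bar u=g^{-1}(g(u)_\delta)$. By Jensen's inequality $\bar u\ge k$ in $\Omega_\delta$, so \eqref{eq:g} gives
\begin{equation}\label{eq:transl}
\|u(\cdot+z)-\bar u\|_{L^2(\Omega_\delta)}\le C\varpi(|z|+\delta).
\end{equation}
Since $\nabla u_\delta=\frac d\delta\fint_{\partial B_\delta}(u(\cdot+z)-\bar u)\frac z{|z|}$, and $|f(a)-f(b)|\le C|a-b|$ for bounded $a,b$ with $b\geq k$, we get
\begin{equation}\label{eq:grad}
\delta\|\nabla u_\delta\|_{L^2(\Omega_\delta)}+\|f(u)_\delta-f(u_\delta)\|_{L^2(\Omega_\delta)}\le C\varpi(\delta).
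\end{equation}
Write $J_\delta=f(u_\delta)P_\delta u+e^\delta$, where
\[
e^\delta=\big(J-f(u)P_\delta u\big)_\delta+\fint_{B_\delta}f(u(x+y))\big(P_\delta u(x+y)-P_\delta u(x)\big)\dd y+\big(f(u)_\delta-f(u_\delta)\big)P_\delta u .
\]
By \eqref{eq:g}, $|J-f(u)P_\delta u|\le C\int_{|z|<\delta}|g(u)(x+z)-g(u)(x)|\,|z|\dd\nu$. So the first term has $L^2$ norm at most $C\delta^{1-s}$. For $|y|<\delta$, the kernel $G_\delta(\cdot-y)-G_\delta$ has integral zero, and hence
\[
|P_\delta u(x+y)-P_\delta u(x)|\le C\delta\int|u(x+z)-\bar u(x)|\,(\delta+|z|)^{-d-2s}\dd z .
\]
By \eqref{eq:transl}, the second term is at most $C\delta^{1-s}$ in $L^2(\Omega_\delta)$. Finally $|P_\delta u|\le C\delta^{1-2s}|\log\delta|$, because $s\ge\frac12$. Therefore
\[
\|e^\delta\|_{L^2(\Omega_\delta)}\le C\delta^{1-s}+C\varpi(\delta)\delta^{1-2s}|\log\delta| .
\]
By \eqref{eq:seq} and \eqref{eq:grad}, both $e^\delta$ and $e^\delta\cdot\nabla u_\delta$, restricted to $\Omega_\delta$, tend to zero in $L^1_{\rm loc}$ along our sequence.

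\smallskip
\noindent\emph{Step 2: Passage to the limit.} The function $u_\delta$ is locally $H^1$ in $(x,t)$, and $\partial_tu_\delta=\nabla\cdot J_\delta$. By the chain rule and Step 1,
\begin{align*}
-\iint\eta(u_\delta)\zeta_t+\iint\eta'(u_\delta)J_\delta\cdot\nabla\zeta&=-\iint\zeta\,\nabla\Gamma'(u_\delta)\cdot P_\delta u+o(1)\\
&=\iint\frac{\Gamma'}f(u_\delta)J_\delta\cdot\nabla\zeta+\iint\zeta\,\Gamma'(u_\delta)\nabla\cdot P_\delta u+o(1).
\end{align*}
Since $\eta'-\Gamma'/f=\Phi'/f$, the two terms with $J_\delta$ produce the second term of \eqref{E'} in the limit. By \eqref{eq:divP},
\[
\Gamma'(u_\delta)\nabla\cdot P_\delta u=\nabla\cdot P_\delta\Gamma(u)-2s\int_{|z|>\delta}R_\Gamma(u_\delta(x),u(x+z))\dd\nu+2s\,\nu(B_\delta^c)\big(\Gamma(u)_\delta-\Gamma(u_\delta)\big).
\]
The first term tends to $\LL\Gamma(u)$ in distributions, and Fatou's lemma applies to the second. By convexity,
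\[
0\le\Gamma(u)_\delta-\Gamma(u_\delta)\le\fint_{B_\delta}\fint_{B_\delta}R_\Gamma\big(u(x+y),u(x+y')\big)\dd y\dd y' .
\]
By \eqref{eq:Rbounds}, the $L^1$ norm of the third term is then at most $C\delta^{-2s}\varpi(\delta)^2$, which tends to zero. This proves \eqref{E'}.
\end{proof}

The term $R_\Phi$ in \eqref{E} has no sign. The next lemma will let us absorb it into $R_\Gamma$, also near vacuum.

\begin{lemma}\label{lem:CS}
Assume $m>1$, $a,b\ge0$, and $S\subset[a\wedge b,a\vee b]$ is an interval with right endpoint $\xi_1>0$. Then
\[
\Big(\int_S|b-\xi|f'(\xi)\dd\xi\Big)^2\le C_m\,\xi_1^{m-3}\,|S|\,|a-b|\int_S|b-\xi|f(\xi)\dd\xi .
\]
\end{lemma}

\begin{proof}
Let $L=\sup_S|b-\xi|\le|a-b|$. The integral on the left is at most $CL\,\xi_1^{m-2}|S|$. On the middle third of $S$ we have $\xi\ge\xi_1/3$ and $|b-\xi|\ge L/3$, so the integral on the right is at least $cL\,\xi_1^{m-1}|S|$.
\end{proof}

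\begin{proof}[Proof of Theorem \ref{thm:pos}]
For $k>0$ take $\eta(\xi)=\frac m2k^{-m}(k-\xi)_+^2$, with $\Gamma=\Phi=0$ on $[k,\infty)$. Then $\int_0^k\Gamma''=1$, and
\[
\eta\le Ck^{2-m},\qquad|\Gamma'|+|\Phi'|\le C,\qquad|\Gamma|+|\Phi|\le Ck,\qquad R_\Gamma(0,b)\ge(b-k)_+ .
\]
We apply Lemma \ref{lem:CS} with $S=[a\wedge b,a\vee b]\cap[0,k]$, so that $\xi_1=k\wedge(a\vee b)$. It gives
\[
R_\Phi^2\le Ck^{2-m}\xi_1^{m-2}(a\vee b)R_\Gamma\le C(k+a+b)R_\Gamma .
\]
Let $\chi=\chi_1(\cdot/\rho)$, where $\chi_1\in C_c^\infty(B_2)$ equals $1$ in $B_1$. By Young's inequality,
\[
|z\cdot\nabla\chi^2|\,|R_\Phi|\le s\chi^2R_\Gamma+C|z|^2|\nabla\chi|^2(k+a+b).
\]
Moreover $\|\LL^\rho u\|_{L^1}+\rho^{d-1}\|\D^\rho u\|_{L^\infty}\le C\rho^{-2s}\|u\|_{L^1}$. We take $\zeta=\theta(t)\chi^2$ in \eqref{E}, with $0\le\theta\in C_c^\infty(I)$, and use \eqref{eq:taylor}:
\[
\iint_{\{u=0,\,|x|<\rho\}}\theta(t)\int_{|z|<\rho}(u(x+z,t)-k)_+\dd\nu\le C\big(k^{2-m}\rho^d+k\rho^{d-2s}+\rho^{-2s}\big).
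\]
Here $C$ does not depend on $k$ and $\rho$. Send $k\to0$ and then $\rho\to\infty$. We find that $\int u(x+z,t)\dd\nu=0$ for a.e.\ $(x,t)\in\{u=0\}$, which is the claim.
\end{proof}

\section{Analysis of the range $\sigma\le\frac12$}\label{sec:cont}

In this section $s\ge\frac12$, and constants depend only on $d,m,s$ unless we say otherwise. We first prove local estimates in moving cylinders, then the Harnack inequality, and finally Theorem \ref{thm:cont}.

\subsection{Local estimates}
Let $X:[-2,0]\to\R^d$ be Lipschitz and $\CC_r=\{(x,t):|x-X(t)|<r,\ -r<t<0\}$. Let $u$ be an energy solution on $(-2,0)$ with $u\le1$ for $|x-X(t)|<3$. Fix a sign and a level $k\in[\frac12,1]$, and put
\[
w=(u-k)_\pm,\qquad\bar w=(u-k)_\mp,\qquad N=\sup_{-2<t<0}\int w(x,t)\,\psi(x-X(t))\dd x .
\]
We use the triple with $\eta=\frac12(\xi-k)_\pm^2$ for which $\Gamma,\Gamma',\Phi,\Phi'$ vanish at $k$. The drift is measured by a number $V\ge1$ such that
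\begin{equation}\label{V}\tag{V}
|\eta(u)\dot X+\Phi'(u)\D^1u|\le Vw^2\qquad\text{in }\ \CC_2 .
\end{equation}

\begin{lemma}\label{lem:DG}
Assume \eqref{V} and let $q=1+\frac{2s}d$. There are constants $c,C>0$ and $\kappa\geq1$ such that:
\begin{enumerate}[\rm(a)]
\item For $\frac12\le r'<r\le2$,
\[
\|w\|_{L^{2q}(\CC_{r'})}^2+\iint_{\CC_{r'}}w\int\bar w(x+z,t)\dd\nu\le\frac C{(r-r')^{d+2}}\Big(V\iint_{\CC_r}w^2+N\iint_{\CC_r}w\Big).
\]
\item $\|w\|_{L^2(\CC_1)}\le CV^\kappa N$.
\item Let $h>0$ and $k\pm h\in[\frac12,1]$, and let \eqref{V} hold for all levels between $k$ and $k\pm h$. If $N\le Vh$ and $\|w\|_{L^2(\CC_1)}\le cV^{-\kappa}h$, then $w\le h$ in $\CC_{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $W=\min\{w,\frac14\}$, and regard $w,\bar w,W$ also as functions of the value of $u$. As $k\geq\frac12$, we have on $[0,1]$
\[
w\le4W,\qquad cw\le\pm\Gamma'\le Cw,\qquad|\Gamma|+|\Phi|+|\Phi'|\le Cw^2 .
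\]
For $a,b\in[0,1]$ we also have
\begin{equation}\label{eq:RR}
R_\Gamma(a,b)\ge c|W(a)-W(b)|^2+c\,w(a)\bar w(b),\qquad R_\Phi(a,b)^2\le C\big(w(a)^2+w(b)^2\big)R_\Gamma(a,b).
\end{equation}
For the first bound, keep in $R_\Gamma$ only those $\xi$ with $0<w(\xi)<\frac14$. They form an interval of length $|W(a)-W(b)|$, on which $f\ge c$ and $|b-\xi|\ge\bar w(b)$. The second bound follows from $|\Phi''|=wf'$ and Lemma \ref{lem:CS} with $S=[a\wedge b,a\vee b]\cap\{w>0\}$, because then $\xi_1\ge\frac12(a\vee b)$.

Let $\rho=\frac12(r-r')$. Take a standard cutoff $\chi=\chi_0(x-X(t),t)$ which equals $1$ in $\CC_{r'}$ and vanishes, for $t<0$, outside $\CC_{r'+\rho}$. By Proposition \ref{prop:chain} and approximation, we may use \eqref{E} with $\zeta=\chi^2$ cut off at a.e.\ final time. We estimate the terms one by one.

By \eqref{eq:RR} and Young's inequality,
\[
2s\zeta R_\Gamma-(z\cdot\nabla\zeta)R_\Phi\ge s\chi^2R_\Gamma-C|z|^2|\nabla\chi|^2\big(w(x,t)^2+w(x+z,t)^2\big).
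\]
The last term contributes at most $C\rho^{-2}\iint_{\CC_r}w^2$. By \eqref{eq:taylor}, so do the terms with $\LL_\rho\zeta$ and $\nabla\cdot\D_\rho\zeta$.

Next, $\zeta_t=\partial_t(\chi_0^2)-\dot X\cdot\nabla\zeta$, and $|\D^\rho u-\D^1u|\le C\rho^{-1}$ in $\CC_2$. By \eqref{V}, the terms with $\zeta_t$ and $\D^\rho u$ together contribute at most $C\rho^{-2}V\iint_{\CC_r}w^2$.

Where $w(x,t)>0$ we have $\pm(u(x+z,t)-u(x,t))\le(w-\bar w)(x+z,t)$. Hence
\[
\Gamma'(u)\LL^\rho u\le C\rho^{-d-2}Nw-c\,w\int_{|z|>\rho}\bar w(x+z,t)\dd\nu\qquad\text{in }\ \CC_2 .
\]
Using the lower bound in \eqref{eq:RR}, we conclude that the right-hand side of (a) controls
\[
\sup_t\int\chi^2w^2\dd x+\iint\chi^2\int_{|z|<\rho}|W(x+z,t)-W(x,t)|^2\dd\nu+\iint\chi^2w\int\bar w(x+z,t)\dd\nu .
\]
Up to another error $C\rho^{-2}\iint_{\CC_r}w^2$, the first two terms control the squared norm of $\chi W$ in $L^\infty_tL^2_x\cap L^2_t\dot H^s_x$. This space embeds in $L^{2q}$ by the Gagliardo--Nirenberg inequality, and (a) follows.

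\smallskip
(b) We have $\|w\|_{L^1(\CC_2)}\le CN$. Interpolating $L^2$ between $L^1$ and $L^{2q}$ in (a) gives
\[
\|w\|_{L^{2q}(\CC_{r'})}\le\tfrac12\|w\|_{L^{2q}(\CC_r)}+C(r-r')^{-\kappa}V^\kappa N\qquad\text{for }\ 1\le r'<r\le2 .
\]
Since $w$ is bounded, the standard iteration \cite[Lemma 6.1]{Gi} removes the first term on the right.

\smallskip
(c) Let $w_j$ correspond to the level $k\pm h(1-2^{-j})$, let $r_j=\frac12+2^{-j-1}$, and let $U_j=h^{-2}\iint_{\CC_{r_j}}w_j^2$. Where $w_{j+1}>0$ we have $w_j>2^{-j-1}h$. Hence H\"older's inequality, (a), and $N\le Vh$ give
\[
U_{j+1}\le h^{-2}\|w_{j+1}\|^2_{L^{2q}(\CC_{r_{j+1}})}\,\big|\CC_{r_j}\cap\{w_{j+1}>0\}\big|^{1-\frac1q}\le C^{j+1}V\,U_j^{2-\frac1q}.
\]
Thus $U_j\to0$ if $U_0\le cV^{-q/(q-1)}$. We enlarge $\kappa$ if necessary.
\end{proof}

\subsection{A Harnack inequality at the maximum}
Let $\beta=\frac1{2(m+1)}$ if $s=\frac12$, and $\beta=\min\{\frac1{2(m+1)},s-\frac12\}$ if $s>\frac12$.

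\begin{proposition}\label{prop:harnack}
Assume $A\ge1$ and $u$ is an energy solution on $I=(-\frac1A,0)$ such that, for $t\in I$,
\begin{equation}\label{H}\tag{H}
u\le1\ \text{ in }B_1,\qquad u\le2\jb x^\beta\ \text{ in }\R^d,\qquad|\D^1u(0,t)|\le A .
\end{equation}
Let $Q'=B_{1/2}\times(-\frac1{2A},0)$ and
\[
Y=\sup_{t\in I}\int|u^{m+1}-1|\,\psi\dd x,\qquad\TT=\sup_{t\in I}\int(u^{m+1}-1)_+\,\psi\dd x .
\]
Then there are constants $C$ and $\kappa_1$ such that
\[
Y\le CA\Big(1-\sup_{Q'}u+\TT\Big)\qquad\text{and}\qquad1-\inf_{Q'}u\le CA^{\kappa_1}Y .
\]
\end{proposition}

\begin{proof}
Let $\Theta(\xi)=|\xi^{m+1}-1|$ and $y(t)=\int\Theta(u)\psi\dd x$. By \eqref{H}, $Y\le C$.

\smallskip
\noindent\emph{Step 1: All times are comparable.} We claim that
\begin{equation}\label{eq:alltimes}
Y\le C\big(y(t)+\TT\big)\qquad\text{for a.e. }t\in I .
\end{equation}
Write $\D^1u(x,t)$ and $\D^1u(0,t)$ as integrals of $u(x',t)$, and let $R=2\jb x$. The region $|x'|<R$ contributes at most $CR^\beta\log(2R)$ to each of them. For $|x'|>R$ the two kernels differ by at most $CR|x'|^{-d-2s}$. Hence
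\begin{equation}\label{eq:far}
|\D^1u(x,t)|\le CA\jb x,\qquad\text{and so}\qquad|\nabla\psi|\,|\D^1u|\le CA\psi .
\end{equation}
Consider the two entropies $\eta_\pm(\xi)=\frac12(1-\xi)^2\pm(1-\xi)$, normalized by $\Gamma(1)=\Phi(1)=\Phi'(1)=0$. Then $|\Gamma|+|\Phi|+|\Phi'|\le C\Theta$ on $[0,\infty)$. By Lemma \ref{lem:CS},
\[
R_\Phi^2\le C(1+a\vee b)^2(a\vee b)^{m-3}|a-b|^2R_\Gamma\le C\big(\Theta(a)+\Theta(b)\big)R_\Gamma .
\]
The last inequality is checked separately for $a\vee b$ in $(0,\frac12]$, $[\frac12,2]$, and $[2,\infty)$.

Since $\psi\in W^{2,1}\cap W^{2,\infty}$, we may use \eqref{E} with $\rho=1$ and $\zeta=\theta(t)\psi(x)$. We absorb $R_\Phi$ by Young's inequality. Then we use $\Gamma'(u)\LL^1u\le\LL^1\Gamma(u)$, \eqref{eq:taylor}, and \eqref{eq:far}, and obtain
\[
\frac{\mathrm d}{\mathrm dt}\int\eta_\pm(u)\psi\dd x\le CA\,y(t)\qquad\text{in the sense of distributions.}
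\]
On $[0,1]$ both $\eta_+$ and $-\eta_-$ are comparable to $\Theta$, and on $[1,\infty)$ we have $|\eta_\pm|\le C\Theta$. Thus
\[
cy-C\TT\le\pm\int\eta_\pm(u)\psi\dd x\le Cy .
\]
Using $\eta_+$ if $t<t'$ and $\eta_-$ if $t'<t$, we get $y(t')\le C(y(t)+\TT)+CA\,|\int_t^{t'}y|$ for a.e.\ $t,t'\in I$. Since $A|I|=1$, Gronwall's inequality gives \eqref{eq:alltimes}.

\smallskip
\noindent\emph{Step 2: A frame that follows the top level.} Fix a Lebesgue point $(x_0,t_0)\in Q'$ of $u$. Let $\ell^{2s}=\veps_0/A$, with $\veps_0$ small. By \eqref{eq:far} and \eqref{H},
\begin{equation}\label{eq:farl}
|\D^\ell u|\le CA+C\ell^{1-2s}|\log\ell|\qquad\text{in }\ B_1\times I .
\end{equation}
Let $\tilde u(x,t)=u(\ell x,t_0+\ell^{2s}t)$. The field $\D^1\tilde u$ is bounded and Lipschitz in $x$, so we can solve
\[
\dot X=-f'(1)\,\D^1\tilde u(X,t)\quad\text{on }[-2,0],\qquad X(0)=x_0/\ell .
\]
As long as $\ell X\in B_1$, \eqref{eq:scaling} and \eqref{eq:farl} give $|\ell\dot X|\le C(\veps_0+\ell|\log\ell|)$, and $\ell\le\sqrt{\veps_0}$. We can therefore fix $\veps_0=\veps_0(d,m,s)\le\frac14$ such that $|\ell X|\le\frac34$ and $3\ell\le\frac14$. Then $\tilde u$ and $X$ are as in Lemma \ref{lem:DG}.

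In $\CC_2$ we have $|\D^1\tilde u|\le C(A+|\log\ell|)\le CA$. We also have $|\nabla\D^1\tilde u|\le C$ there. Indeed, $\tilde u(x+z,t)\le C\jb z^\beta$, and the gradient of the kernel of $\D^1$ is bounded by a multiple of $\psi\dd z$ plus the surface measure of $\partial B_1$. Consequently
\[
|\eta(\tilde u)\dot X+\Phi'(\tilde u)\D^1\tilde u|\le Cw^2+CA\,|\Phi'(\tilde u)-f'(1)\eta(\tilde u)|\qquad\text{in }\ \CC_2 .
\]
Since $\Phi'(\xi)-f'(1)\eta(\xi)=\int_k^\xi(f'-f'(1))\eta'$, condition \eqref{V} holds for every $k\in[\frac12,1]$ with
\begin{equation}\label{eq:Vs}
V=C\big(1+(1-k)A\big)\ \text{ for the sign }+,\qquad V=CA\ \text{ for the sign }- .
\end{equation}
The set $\CC_{1/2}$ has positive density at the Lebesgue point $(X(0),0)$. So any bound for $\tilde u$ in $\CC_{1/2}$ also holds for $u(x_0,t_0)$.

\smallskip
\noindent\emph{Step 3: The first inequality.} Let $h>\max\{1-u(x_0,t_0),\TT\}$. It suffices to show that $Y\le CAh$, and since $Y\le C$ we may assume $Ah\le\frac18$. We use the sign $+$ and levels $k\in[1-3h,1]$. The function $(u-1)_+$ vanishes in $B_1$ and $|\ell X|\le\frac34$, so
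\[
N\le Ch+\sup_t\,\ell^{2s}\int\frac{(u-1)_+}{|x-\ell X|^{d+2s}}\dd x\le C(h+\TT)\le Ch .
\]
By \eqref{eq:Vs}, we can take $V$ to be a constant independent of $A$, and so large that $N\le Vh$.

The conclusion of Lemma \ref{lem:DG}(c) for $k=1-2h$ is false, because $u(x_0,t_0)>1-h$. Hence $\|(\tilde u-1+2h)_+\|_{L^2(\CC_1)}\ge ch$. As $\tilde u\le1$ in $\CC_1$, this gives
\[
|\CC_1\cap\{\tilde u>1-2h\}|\ge c .
\]
Now apply Lemma \ref{lem:DG}(a) with $k=1-3h$, $r'=1$, and $r=2$. Its right-hand side is at most $Ch^2$, and $w\ge h$ on the set above. So
\[
\int\big(1-3h-\tilde u(x+z,t)\big)_+\dd\nu\le Ch
\]
on a subset of $\CC_1$ of positive measure. We return to the original variables and note that $|x-x'|^{-d-2s}\ge c\psi(x')$ for $x\in B_1$. For a set of times of positive measure we obtain
\[
\int(1-3h-u)_+\psi\dd x\le Ch\,\ell^{-2s}\le CAh .
\]
At these times $y(t)\le C(Ah+h+\TT)\le CAh$, and \eqref{eq:alltimes} gives $Y\le CAh$.

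\smallskip
\noindent\emph{Step 4: The second inequality.} We use the sign $-$, $k=1$, and $V=CA$. Here $N\le C\ell^{-d}Y$. Let $h=C'V^{2\kappa}\ell^{-d}Y$ with $C'$ large; we may assume $h>0$. If $h\le\frac12$, then parts (b) and (c) of Lemma \ref{lem:DG} give $1-u(x_0,t_0)\le h$. If $h>\frac12$, then trivially $1-u(x_0,t_0)\le2h$. Since $h\le CA^{\kappa_1}Y$, the proof is complete.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
We estimate the oscillation of $u$ in backward cylinders at an arbitrary point with $t\ge\tau$. After a translation and the scaling \eqref{eq:scaling}, the point is the origin, and $u\le1$ and $|\D^1u|\le A_*$ in $\R^d\times(-1,0)$. The scaling factors and $A_*\ge1$ depend only on $d,m,s,M,\tau$.

\smallskip
\noindent\emph{Step 1: The cylinders.} We define numbers $\mu_n$, and a nondecreasing sequence $A_n\ge1$, by induction. Let $\mu_n=1$ for $n\le0$. Given $\mu_n$ and $A_n$ for some $n\geq0$, set
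\[
r_n=4^{-n},\qquad\tau_n=\frac{r_n^{2s}\mu_n^{1-m}}{A_n},\qquad Q_n=B_{r_n}\times(-\tau_n,0),\qquad Q_n'=B_{r_n/2}\times(-\tfrac{\tau_n}2,0),
\]
\[
\mu_{n+1}=\max\Big\{4^{-\beta}\mu_n,\ \sup_{Q_n'}u\Big\},\qquad h_n=1-\frac{\mu_{n+1}}{\mu_n},\qquad H_n=\sum_{j\le n}2^{j-n}h_j,
\]
with $h_j=0$ for $j<0$. The choice of $A_n$ is made in Steps 2 and 3.

Since $4^{\beta(m+1)}\le2$ and $2s\geq1$, we have $\tau_{n+1}\le\tau_n/2$. Hence $Q_{n+1}\subset Q_n'$, $u\le\mu_n$ in $Q_n$, and $0\le h_n\le1-4^{-\beta}$. Let $u_n$ be the rescaling \eqref{eq:scaling} of $u$ with $r=r_n$ and $\mu=\mu_n$. For $-1/A_n<t<0$,
\[
u_n\le\mu_{n-i}/\mu_n\le4^{\beta i}\qquad\text{in }B_{4^i},\quad i\geq0 .
\]
So $u_n$ satisfies the first two conditions in \eqref{H}. We will choose $A_n$ so that it satisfies the third with $A=A_n$.

Let $Y_n$ and $\TT_n$ be the quantities of Proposition \ref{prop:harnack} for $u_n$. By telescoping, $(\mu_{n-i}/\mu_n)^{m+1}-1\le C\sum_{l=1}^i2^lh_{n-l}$. Hence
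\[
\TT_n\le C\sum_{i\ge1}4^{-i}\sum_{l=1}^i2^lh_{n-l}\le CH_n .
\]
Also $1-\sup_{Q'}u_n\le Ch_n$, because either the left-hand side equals $h_n$, or $h_n=1-4^{-\beta}$. Put $\omega_n=\mu_n-\inf_{Q_n}u$. This sequence is nonincreasing and bounds the oscillation of $u$ in $Q_n$. Proposition \ref{prop:harnack} gives
\begin{equation}\label{eq:rec}
Y_n\le CA_nH_n\qquad\text{and}\qquad\omega_{n+1}\le CA_n^{\kappa_1+1}\mu_nH_n .
\end{equation}

\noindent\emph{Step 2: The case $\sigma<\frac12$.} Since $\beta<2s-1$, the growth bound on $u_n$ gives $|\D^1u_n(0,t)|\le C$. So we take $A_n$ equal to a constant. Let $\omega_j=\omega_0$ for $j<0$, and $S_n=\sum_{j\le n}2^{j-n}\omega_j$. For $j\le n$ we have $\mu_nh_j\le\mu_j-\mu_{j+1}\le\omega_j-\omega_{j+1}$, and hence $\mu_nH_n\le S_n-S_{n+1}$. By \eqref{eq:rec},
\[
S_{n+1}=\tfrac12S_n+\omega_{n+1}\le\tfrac12S_n+C(S_n-S_{n+1}),\qquad\text{that is,}\qquad S_{n+1}\le\frac{C+\frac12}{C+1}S_n .
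\]
Thus $\omega_n$ decays geometrically, while $\tau_n\ge c\,16^{-n}$. This gives the H\"older estimate.

\smallskip
\noindent\emph{Step 3: The case $\sigma=\frac12$.} Take $A_0=A_*$. By \eqref{eq:scaling} and the oddness of the kernel, at corresponding times,
\[
(1-h_n)\,\D^1u_{n+1}(0)=\D^{1/4}u_n(0)=\D^1u_n(0)+\int_{\frac14<|z|<1}(u_n(z)-1)\,z\dd\nu .
\]
The last integral is bounded by $CY_n\le CA_nH_n$. So we may take $A_{n+1}=(1+C_1H_n)A_n$ for a constant $C_1$. Since
\[
\sum_{j<n}H_j\le2\sum_{j<n}h_j\le2\log\frac1{\mu_n},
\]
we obtain the key bound
\[
A_n\le A_*\,\mu_n^{-2C_1}.
\]
We now sum the second inequality in \eqref{eq:rec}. With $\kappa_2=2C_1(\kappa_1+1)+1$ and $C$ depending also on $A_*$, we get $n\omega_n\le C\mu_n^{-\kappa_2}$. But $\omega_n\le\mu_n$, and therefore
\[
\omega_n\le Cn^{-1/(1+\kappa_2)} .
\]
Finally $\tau_n\ge4^{-n}/A_n\ge A_*^{-1}4^{-(1+2C_1\beta)n}$. This gives the logarithmic estimate.
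\end{proof}

\section{Analysis of fronts and shocks}\label{sec:shocks}

For $\sigma>\frac12$ the kernel of $\D$ is locally integrable. We then write
\[
E(x,t)=-\D u(x,t)=c_0\int\frac{x-x'}{|x-x'|^{d+2s}}\,u(x',t)\dd x',
\]
so that \eqref{FPE} becomes $\partial_tu+\nabla\cdot(f(u)E)=0$.

\begin{lemma}\label{lem:field}
Assume $\sigma>\frac12$ and $u$ is an energy solution of \eqref{FPE}--\eqref{IC}. Then $u$ conserves mass. Moreover, $E$ is bounded and H\"older continuous with exponent $1-2s$ in $\R^d\times[0,\infty)$, with constants depending only on $d,m,s$, $\|u\|_{L^\infty}$, and $\|u_0\|_{L^1}$.
\end{lemma}

\begin{proof}
We have $\|\D_Ru\|_{L^1}+R^d\|\D^Ru\|_{L^\infty}\le CR^{1-2s}\|u\|_{L^1}$. Testing the equation with a cutoff at scale $R$ therefore gives an error $O(R^{-2s})$, and mass is conserved. It follows that $E$ and $f(u)E$ are bounded. Since $\|\nabla G_\delta\|_{L^1}\le C\delta^{-2s}$, the equation shows that $P_\delta u$ is Lipschitz in $(x,t)$ with constant $C\delta^{-2s}$. Also $|\D u-P_\delta u|\le C\delta^{1-2s}$. We conclude by taking $\delta$ equal to the distance between the two points.
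\end{proof}

\subsection{The case $m>2$}
We show that a solution which is too regular cannot spread.

\begin{proof}[Proof of Theorem \ref{thm:shock}(a)]
Let $\mathcal K$ be the convex hull of the compact set $\supp u(\cdot,t_1)$. Mass is conserved and $\|u(\cdot,t)\|_{L^\infty}\to0$, so there is $t_2>t_1$ with $\supp u(\cdot,t_2)\not\subset\mathcal K$. Suppose that $u$ has the regularity excluded by the theorem in $\R^d\times[t_1,t_2]$. Then $u\in C([t_1,t_2];L^1)$, by conservation of mass.

Let $p=1$ if $\sigma>\frac12$, and $p=2$ otherwise. For a unit vector $\mathbf n$ and large $\Lambda$, put
\[
\zeta(x)=\exp(\Lambda\,x\cdot\mathbf n),\qquad Z(t)=\int u^p\zeta\dd x .
\]
If $Z(t)<\infty$ for all $\Lambda$, then $\Lambda^{-1}\log Z(t)\to\sup\{x\cdot\mathbf n:x\in\supp u(\cdot,t)\}$ as $\Lambda\to\infty$. So we reach a contradiction once we prove that
\begin{equation}\label{eq:Zgoal}
Z'\le o(\Lambda)\,Z\qquad\text{on }(t_1,t_2),\quad\text{as }\Lambda\to\infty .
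\end{equation}

\noindent\emph{Step 1: A differential inequality.} In this step we only use that $|\nabla\zeta|\le\Lambda\zeta$ and $|D^2\zeta|\le\Lambda^2\zeta$. The bounded weights $\zeta/(1+\delta\zeta)$ have the same properties, and they are admissible by dominated convergence. To justify the computations, we do them first for these weights, apply Gronwall's inequality, and let $\delta\to0$. In particular $Z$ is bounded on $[t_1,t_2]$.

If $\sigma>\frac12$, the equation gives $Z'\le C\Lambda\int u^{m-1}\zeta\le C\Lambda Z$. Hence the support is uniformly bounded on $[t_1,t_2]$, and the continuous function $u$ has a spatial modulus of continuity $\omega$ there.

If $\sigma\le\frac12$, let $\omega$ be the assumed modulus, capped at $\|u\|_{L^\infty}$. We use \eqref{E} with
\[
\eta=\tfrac12\xi^2,\qquad\Gamma=\tfrac{\xi^{m+1}}{m(m+1)},\qquad\Phi=(m-1)\Gamma,\qquad\rho=\tfrac1{(m-1)\Lambda}.
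\]
Then $2s\zeta R_\Gamma-(z\cdot\nabla\zeta)R_\Phi\ge0$ for $|z|<\rho$. Moreover
\[
|\D^\rho u|+\rho|\LL^\rho u|\le Cb,\qquad\text{where}\qquad b=1+\int_\rho^1\omega(r)r^{-2s}\dd r .
\]
Define $\rho$ and $b$ in the same way for $\sigma>\frac12$. In view of \eqref{eq:taylor}, we have in all cases
\begin{equation}\label{eq:Z}
Z'\le C\Lambda\int u^p\zeta\,\big(\Lambda^{2s-1}u^{m-1}+b\,u^{m-2}\big)\dd x .
\end{equation}

\noindent\emph{Step 2: The weight only sees small values of $u$.} Let $\ell=\Lambda^{-1}\log^2\Lambda$ and $\veps=2\omega(\ell)$. If $u(x,t)>\veps$, then $u(x,t)\le2u(x+\ell\mathbf n,t)$. Hence
\[
\int_{\{u>\veps\}}u^p\zeta\dd x\le4\exp(-\log^2\Lambda)\,Z .
\]
The exponential factor is smaller than any power of $\Lambda$. So \eqref{eq:Zgoal} follows from \eqref{eq:Z} if
\[
\Lambda^{2s-1}\veps^{m-1}+b\,\veps^{m-2}\to0 .
\]
In case (i) this holds because $b$ is bounded, $\veps\to0$, and $m>2$. In case (ii) we may assume $\gamma<1$. Then $b\le C(\log\Lambda)^{1-\gamma}$, and the expression is $O\big((\log\Lambda)^{1-\gamma(m-1)}\big)$. In case (iii) we may assume $\gamma<2s-1$. Then $b\le C\Lambda^{2s-1-\gamma}$, and the expression is $O\big(\Lambda^{1-2\sigma-\gamma(m-1)}(\log\Lambda)^{2m}\big)$. Both tend to zero.
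\end{proof}

\subsection{The case $1<m<2$}
Here we show that the mass function of a continuous radial solution is semiconcave, with a bound that does not depend on the modulus of continuity. Steep data violate this bound.

\begin{proof}[Proof of Theorem \ref{thm:shock}(b)]
\emph{Step 1: The data.} Let $\phi$ and $\phi_\veps$ be smooth radial functions with values in $[0,1]$. We take $\phi\not\equiv0$ supported in $B_1$, and $\phi_\veps$ supported in $\{2\le|x|\le4\}$ with $\phi_\veps=1$ for $2+\veps\le|x|\le3$. For $\delta\in(0,1)$, let $u_0=\phi+\delta\phi_\veps$. Lemma \ref{lem:visc} gives a radial entropy solution $u\le1$. Write $E=e(r,t)x/r$, where $r=|x|$.

The field generated by $\phi$ points strictly outwards for $r>1$. By Lemma \ref{lem:field}, we can fix $\delta,e_0,t_*>0$, all independent of $\veps$, such that
\[
e\ge e_0\qquad\text{in }\ [\tfrac32,3]\times[0,2t_*] .
\]
Let $P=\frac1{2-m}$. The function $a=r^{d-1}e^P$ is bounded in $C^{1-2s}$ on this rectangle, uniformly in $\veps$.

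Suppose that $u$ is continuous for $t>0$. Then $v(r,t)=\int_0^ru(\varrho,t)\varrho^{d-1}\dd\varrho$ is $C^1$ for $r,t>0$, with
\[
v_r=r^{d-1}u,\qquad v_t=-r^{d-1}e\,u^{m-1}.
\]

\noindent\emph{Step 2: Variation of a characteristic.} Fix $t_0\in(0,t_*)$. By Peano's theorem there is a solution of
\[
\theta'(r)=\frac{u^{2-m}}{(m-1)e}\big(r,\theta(r)\big),\qquad\theta(2)=t_0 .
\]
Since $0\le\theta'\le C$, it exists and stays in the rectangle for $r\in[2,2+\ell_0]$, where $\ell_0\in(0,1]$ does not depend on $\veps$ and $t_0$.

Let $\ell\le\ell_0$ and $|h|\le\ell/2$. Put $\lambda=1-h/\ell$ and $r_h(r)=2+h+\lambda(r-2)$, so that $r_h(2+\ell)=2+\ell$. There is $c_m>0$ such that
\[
\xi-b\,\xi^{m-1}\ge-c_mb^P\qquad\text{for }\xi,b\ge0,
\]
with equality when $\xi^{2-m}=(m-1)b$. Taking $b=e\theta'/\lambda$, we get
\[
\frac{\mathrm d}{\mathrm dr}v(r_h,\theta)=r_h^{d-1}\big(\lambda u-e\,\theta'u^{m-1}\big)\ge-c_m\lambda^{1-P}a(r_h,\theta)\,(\theta')^P,
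\]
with equality for $h=0$. Integration gives
\[
v(2+h,t_0)\le v\big(2+\ell,\theta(2+\ell)\big)+c_m\Big(1-\frac h\ell\Big)^{1-P}\int_2^{2+\ell}a(r_h,\theta)(\theta')^P\dd r,
\]
again with equality for $h=0$. Now let $h>0$. We add the inequalities for $h$ and $-h$, subtract twice the equality, and use $|r_{\pm h}-r|\le h$:
\[
v(2+h,t_0)+v(2-h,t_0)-2v(2,t_0)\le C\ell\Big(\frac{h^2}{\ell^2}+h^{1-2s}\Big).
\]

\noindent\emph{Step 3: Conclusion.} Choose $h=2\veps$ and $\ell=h^{\frac12+s}$, which is allowed for small $\veps$ since $s<\frac12$. As $t_0\to0$, the left-hand side tends to a limit that is at least $\delta\veps$. Hence $\delta\veps\le C\veps^{\frac32-s}$, with $C$ independent of $\veps$. This is false for small $\veps$.
\end{proof}

\subsection{Non-uniqueness}
We modify the viscous approximation in a thin strip around a line. The modification disappears from the weak formulation in the limit, but it leaves a constraint on the flux across the line.

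\begin{proof}[Proof of Theorem \ref{thm:nonuniq}]
Let $u\le\|u_0\|_{L^\infty}$ be an entropy solution from Lemma \ref{lem:visc}, and let $K=2\|u_0\|_{L^\infty}$. In that lemma the limit has the same mass as the approximations, by Lemma \ref{lem:field}. Hence the primitives converge pointwise. In particular $v(x,t)=\int_{-\infty}^xu(x',t)\dd x'$ is Lipschitz, with $v_x=u$ and $v_t=-f(u)E$.

\smallskip
\noindent\emph{Step 1: The line.} For every $t$,
\[
\int uE\tanh x\dd x=\frac{c_0}2\int\!\!\int\frac{(\tanh x-\tanh x')(x-x')}{|x-x'|^{1+2s}}\,u(x,t)u(x',t)\dd x\dd x'>0 .
\]
So for a.e.\ $t_0>0$ there is $x_0$ such that $v$ is differentiable at $(x_0,t_0)$, with
\[
v_x=a\in(0,K),\qquad v_t=-f(a)e_0,\qquad e_0=E(x_0,t_0)\ne0 .
\]
Let $\lambda=e_0K^{m-2}$ and $X(t)=x_0+\lambda(t-t_0)$. Since $m\neq2$,
\begin{equation}\label{eq:flux1}
\frac{\mathrm d}{\mathrm dt}v(X(t),t)\Big|_{t=t_0}=e_0\,a\,\big(K^{m-2}-a^{m-2}\big)\ne0 .
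\end{equation}

\noindent\emph{Step 2: A second solution.} We apply Lemma \ref{lem:visc} from time $t_0$, with datum $u(\cdot,t_0)$ and
\[
b_\veps(\xi)=e_0\Big(f_\veps(\xi)-\frac{f_\veps(K)}K\xi\Big).
\]
We let $\chi_\veps$ be a standard cutoff which equals $1$ for $|x-X(t)|\le\sqrt\veps$, $|t-t_0|\le1$, and is supported in the strip of twice this width and length. Let $u^\veps$ be the approximations and $\tilde u$ their limit. Denote the primitives by $v^\veps,\tilde v$ and the fields by $E^\veps,\tilde E$. Where $\chi_\veps=1$,
\[
v^\veps_t+\lambda v^\veps_x=\veps u^\veps_x-f_\veps(u^\veps)(E^\veps-e_0)+\Big(\lambda-e_0\frac{f_\veps(K)}K\Big)u^\veps .
\]
We average over $|x-X(t)|<\sqrt\veps$ and integrate in time. The first term on the right contributes $O(\sqrt\veps)$, and the last one $o(1)$. The functions $v^\veps$ and $E^\veps$ are bounded, equicontinuous in $x$, and pointwise convergent. Since $\tilde E$ is continuous and $\tilde E(x_0,t_0)=e_0$, we obtain in the limit
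\[
|\tilde v(X(t),t)-v(x_0,t_0)|\le f(K)\int_{t_0}^t|\tilde E(X(t'),t')-e_0|\dd t'=o(t-t_0)\qquad\text{as }t\downarrow t_0 .
\]
By \eqref{eq:flux1}, $\tilde u(\cdot,t)\ne u(\cdot,t)$ for all $t>t_0$ close to $t_0$.

Gluing $u$ on $(0,t_0]$ to $\tilde u$ on $(t_0,\infty)$ gives an energy solution of \eqref{FPE}--\eqref{IC} which separates from $u$ exactly at time $t_0$. Different values of $t_0$ give different solutions.
\end{proof}

\appendix
\section{Vanishing viscosity for $\sigma>\frac12$}

Let $K>0$, $\veps\in(0,1)$, and $f_\veps(\xi)=f(\xi+\veps)-f(\veps)$. Let $b_\veps:[0,K]\to\R^d$ be smooth and uniformly bounded, with $b_\veps(0)=b_\veps(K)=0$. Let $\chi_\veps\in C_c^\infty(\R^{d+1};[0,1])$ satisfy $\|\chi_\veps\|_{L^1}\to0$ and $\|\nabla_x\chi_\veps\|_{L^1}\le C$. With a radial mollifier $\varrho_\veps$, consider
\begin{equation}\label{eq:visc}
\partial_tu^\veps=\veps\Delta u^\veps+\nabla\cdot\big(f_\veps(u^\veps)\D u^\veps+\chi_\veps b_\veps(u^\veps)\big),\qquad u^\veps(\cdot,0)=u_0*\varrho_\veps .
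\end{equation}

\begin{lemma}\label{lem:visc}
Assume $m>1$, $\sigma>\frac12$, $u_0\in L^1(\R^d)$, and $0\le u_0\le K$. Then \eqref{eq:visc} has a global smooth solution with $0\le u^\veps\le K$ and constant mass. Along a subsequence, $u^\veps\to u$ a.e.\ and weakly-$*$ for each $t$, and $\D u^\veps\to\D u$ pointwise. The limit $u$ is an energy solution of \eqref{FPE}--\eqref{IC}, and $g(u)\in L^2(0,T;H^s)$ for all $T$. If $\chi_\veps=0$, then $u$ is an entropy solution, and it is radial if $u_0$ is.
\end{lemma}

\begin{proof}
Extend $f_\veps$ and $b_\veps$ to smooth compactly supported functions on $\R$. The operator $\D$ is bounded from $L^1\cap L^\infty$ to $L^\infty$ and commutes with derivatives. Duhamel's formula and the contraction principle give a unique local solution, with all spatial derivatives in $L^1\cap L^\infty$. It continues as long as its $L^1\cap L^\infty$ norm stays bounded.

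The flux in the divergence is $u^\veps$ times a smooth bounded field. So $u^\veps\ge0$ and mass is conserved. Since $b_\veps(K)=0$, Kato's inequality gives
\[
\frac{\mathrm d}{\mathrm dt}\int(u^\veps-K)_+\le f_\veps(K)\int_{\{u^\veps>K\}}\LL u^\veps\le f_\veps(K)\int\LL(u^\veps-K)_+=0 .
\]
Hence $u^\veps\le K$, and the solution is global.

Let $F_\veps$, $g_\veps$, $\mathcal B_\veps$ be the primitives of $f_\veps$, $\sqrt{f_\veps}$, $b_\veps$ that vanish at $0$. By the Cauchy--Schwarz inequality, $(g_\veps(a)-g_\veps(b))^2\le(F_\veps(a)-F_\veps(b))(a-b)$. Testing \eqref{eq:visc} with $u^\veps$ therefore gives
\[
\int_0^\infty\|g_\veps(u^\veps)\|_{\dot H^s}^2\dd t\le\tfrac12\|u_0\|_{L^2}^2+\iint|\nabla\chi_\veps|\,|\mathcal B_\veps(u^\veps)|\le C .
\]
We have $f_\veps(\xi)\ge c\,\xi^{1\vee(m-1)}$ on $[0,K]$, so the inverses of $g_\veps$ are equicontinuous. Thus the spatial translates of $u^\veps$ are equicontinuous in $L^1_{\rm loc}$. Also $\partial_tu^\veps$ is bounded in $L^\infty(0,\infty;W^{-2,\infty})$. By mollification in $x$ and the Arzel\`a--Ascoli theorem, a subsequence converges in $L^1_{\rm loc}$, a.e., and weakly-$*$ for each $t$.

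The kernel of $\D$ is locally integrable and vanishes at infinity, so $\D u^\veps\to\D u$ pointwise and boundedly. Since $\chi_\veps b_\veps(u^\veps)\to0$ in $L^1$, the limit solves \eqref{FPE}--\eqref{IC}. Since $g_\veps\to\frac2{m+1}g$ uniformly, Fatou's lemma gives the bound on $g(u)$.

Finally let $\chi_\veps=0$ and let $\eta$ be smooth and convex. Then $u^\veps$ satisfies \eqref{E'} with $f_\veps$ in place of $f$ and with the extra term $\veps\iint\eta(u^\veps)\Delta\zeta$ on the right. We pass to the limit by dominated convergence and Fatou's lemma. Radial symmetry follows from uniqueness for \eqref{eq:visc}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} N.~Alibaud. Entropy formulation for fractal conservation laws. \emph{J. Evol. Equ.}, 7:145--175, 2007.

\bibitem{AA} N.~Alibaud and B.~Andreianov. Non-uniqueness of weak solutions for the fractal Burgers equation. \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire}, 27:997--1016, 2010.

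\bibitem{ADV} N.~Alibaud, J.~Droniou, and J.~Vovelle. Occurrence and non-appearance of shocks in fractal Burgers equations. \emph{J. Hyperbolic Differ. Equ.}, 4:479--499, 2007.

\bibitem{BIK} P.~Biler, C.~Imbert, and G.~Karch. The nonlocal porous medium equation: Barenblatt profiles and other weak solutions. \emph{Arch. Ration. Mech. Anal.}, 215:497--529, 2015.

\bibitem{BKM} P.~Biler, G.~Karch, and R.~Monneau. Nonlinear diffusion of dislocation density and self-similar solutions. \emph{Comm. Math. Phys.}, 294:145--168, 2010.

\bibitem{BV} M.~Bonforte and J.~L. V\'azquez. Quantitative local and global a priori estimates for fractional nonlinear diffusion equations. \emph{Adv. Math.}, 250:242--284, 2014.

\bibitem{CCV} L.~Caffarelli, C.~H. Chan, and A.~Vasseur. Regularity theory for parabolic nonlinear integral operators. \emph{J. Amer. Math. Soc.}, 24:849--869, 2011.

\bibitem{CSV} L.~Caffarelli, F.~Soria, and J.~L. V\'azquez. Regularity of solutions of the fractional porous medium flow. \emph{J. Eur. Math. Soc.}, 15:1701--1746, 2013.

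\bibitem{CVa} L.~Caffarelli and A.~Vasseur. Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation. \emph{Ann. of Math.}, 171:1903--1930, 2010.

\bibitem{CV11} L.~Caffarelli and J.~L. V\'azquez. Nonlinear porous medium flow with fractional potential pressure. \emph{Arch. Ration. Mech. Anal.}, 202:537--565, 2011.

\bibitem{CV15} L.~Caffarelli and J.~L. V\'azquez. Regularity of solutions of the fractional porous medium flow with exponent 1/2. \emph{Algebra i Analiz}, 27(3):125--156, 2015.

\bibitem{CS} P.~Cannarsa and C.~Sinestrari. \emph{Semiconcave functions, Hamilton--Jacobi equations, and optimal control}. Birkh\"auser, 2004.

\bibitem{CGV1} J.~A. Carrillo, D.~G\'omez-Castro, and J.~L. V\'azquez. A fast regularisation of a Newtonian vortex equation. \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire}, 39:705--747, 2022.

\bibitem{CGV2} J.~A. Carrillo, D.~G\'omez-Castro, and J.~L. V\'azquez. Vortex formation for a non-local interaction model with Newtonian repulsion and superlinear mobility. \emph{Adv. Nonlinear Anal.}, 11:937--967, 2022.

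\bibitem{CdC} A.~Chodron de Courcel. On clogged and fast diffusions in porous media with fractional pressure. arXiv:2501.11645.

\bibitem{CJ} S.~Cifani and E.~R. Jakobsen. Entropy solution theory for fractional degenerate convection-diffusion equations. \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire}, 28:413--441, 2011.

\bibitem{CG} R.~M. Colombo and P.~Goatin. A well posed conservation law with a variable unilateral constraint. \emph{J. Differential Equations}, 234:654--675, 2007.

\bibitem{CET} P.~Constantin, W.~E, and E.~S. Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.}, 165:207--209, 1994.

\bibitem{dTGJ} F.~del Teso, D.~G\'omez-Castro, and E.~R. Jakobsen. Finite-volume schemes for the Porous-Medium Equation with non-local pressure. arXiv:2612.10132.

\bibitem{dTJ} F.~del Teso and E.~R. Jakobsen. A convergent finite difference-quadrature scheme for the porous medium equation with nonlocal pressure. \emph{Found. Comput. Math.}, accepted 2025. arXiv:2303.05168.

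\bibitem{Gi} E.~Giusti. \emph{Direct methods in the calculus of variations}. World Scientific, 2003.

\bibitem{ITV} C.~Imbert, R.~Tarhini, and F.~Vigneron. Regularity of solutions of a fractional porous medium equation. arXiv:1910.00328.

\bibitem{KNS} A.~Kiselev, F.~Nazarov, and R.~Shterenberg. Blow up and regularity for fractal Burgers equation. \emph{Dyn. Partial Differ. Equ.}, 5:211--240, 2008.

\bibitem{LW} N.~Liao and M.~Weidner. Time-insensitive nonlocal parabolic Harnack estimates. arXiv:2409.20097.

\bibitem{STV16} D.~Stan, F.~del Teso, and J.~L. V\'azquez. Finite and infinite speed of propagation for porous medium equations with nonlocal pressure. \emph{J. Differential Equations}, 260:1154--1199, 2016.

\bibitem{STV18} D.~Stan, F.~del Teso, and J.~L. V\'azquez. Porous medium equation with nonlocal pressure. In \emph{Current research in nonlinear analysis}, Springer Optim. Appl. 135, pages 277--308. Springer, 2018. Numbering as in arXiv:1801.04244.

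\bibitem{STV19} D.~Stan, F.~del Teso, and J.~L. V\'azquez. Existence of weak solutions for a general porous medium equation with nonlocal pressure. \emph{Arch. Ration. Mech. Anal.}, 233:451--496, 2019.

\end{thebibliography}

\end{document}
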